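# Hyperpolar actions and isoparametric submanifolds of symmetric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify hyperpolar actions of arbitrary cohomogeneity on all symmetric spaces of noncompact type. Each has the same orbits as the horospherical extension of a product of a Hermann action, cohomogeneity one actions and translations. More generally, we reduce the classification of isoparametric submanifolds with flat sections, in any simply connected symmetric space, to the hypersurface case and the Euclidean case. The proof is local and uses no classification. In compact type it gives a local version of the theorems of Christ and Kollross.

## 1. Introduction

Throughout, $M$ is a simply connected Riemannian symmetric space and $\mathfrak g$ is the Lie algebra of its transvection group. Thus $\mathfrak g$ is reductive, and its centre corresponds to the Euclidean factor.

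A closed connected group of isometries acts *hyperpolarly* if some flat totally geodesic submanifold meets all orbits, always orthogonally. Its principal orbits are *isoparametric with flat sections* in the sense of Heintze, Liu and Olmos [HLO]. This means that the normal bundle is flat, the normal spaces are tangent to flats, and nearby local parallel submanifolds have constant mean curvature in radial directions. Below, "isoparametric" always includes flatness of the sections.

### Previous results

In compact type, complete irreducible isoparametric submanifolds of codimension at least two are homogeneous (Christ [Ch], completed by Gorodski and Heintze [GH]). They are orbits of Hermann actions by Kollross's classification [Ko1, Ko3].

In noncompact type both problems have remained open; see [DDS] and the introduction of [DL]. Hyperpolar actions were understood in these cases:

- without singular orbits (Berndt, Díaz-Ramos and Tamaru [BDT]);
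- for reductive algebraic groups (Kollross [Ko2]);
- with a totally geodesic orbit, on irreducible spaces (Koike [K2]);
- in cohomogeneity one (completed by Sanmartín-López and Solonenko [SS], building on Berndt and Tamaru [BT]).

Koike [K3] treated full, irreducible, complete, analytic isoparametric submanifolds of codimension at least two. He proved that they are Hermann orbits if they have a reflective focal submanifold. He also proved that they are homogeneous if they are curvature-adapted and satisfy a spanning condition on complex focal radii. Homogeneity fails in general [DV, DS]. Chen, Liu and Yang [CLY] recently settled higher codimension in products of two space forms.

### New results

We need two constructions.

A **Hermann action**, on a space without Euclidean factor, is the action of the connected group with Lie algebra $\operatorname{Fix}\sigma$, where $\sigma\in\operatorname{Aut}\mathfrak g$ and $\sigma^2=1$. We allow $\sigma=1$. We also allow $\sigma$ to exchange ideals on which the metric is scaled differently. An orbit is *regular* if it has maximal dimension.

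Let $\mathfrak q=\mathfrak l\oplus\mathfrak n$ be a parabolic subalgebra of $\mathfrak g$, possibly $\mathfrak g$ itself, with Levi factor $\mathfrak l$ invariant under the symmetry at a point $o$. Let $F$ be the orbit of $o$ under the connected group of $\mathfrak l$, and let $N=\exp\mathfrak n$. Then $F$ is totally geodesic, $N\times F\to M$ is a diffeomorphism, and the translates $nF$ are orthogonal to the $N$-orbits. The resulting Riemannian submersion $\pi:M\to F$ is a **horospherical projection**. Pulling back by $\pi$ is a form of the canonical extension of [BT, DV].

If $M$ is of noncompact type, then $F=B\times E$. Here the boundary component $B$ is of noncompact type or a point, and $E$ is Euclidean. The translations of $E$ come from the split part $\mathfrak a$ of the centre of $\mathfrak l$.

**Theorem A.** *Let $M$ be of noncompact type. A closed connected group of isometries acts hyperpolarly if and only if it has the same orbits as a group*
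$$(H_\sigma\, H_1\cdots H_s\, T)\,N .$$
*Here $N$ and $F=B\times E$ belong to a parabolic subalgebra, $B=B_\sigma\times B_1\times\dots\times B_s$ is a Riemannian product, and:*

- *$H_\sigma$ acts on $B_\sigma$ by a Hermann action;*
- *each $H_i$ is closed and connected, and acts on $B_i$ with cohomogeneity one;*
- *$T$ is a connected subgroup of $\exp\mathfrak a$.*

Any factor may be absent. Involutions were classified by Berger [Be] and cohomogeneity one actions in [SS], so Theorem A gives an explicit list. As in [SS], we do not determine which entries of the list are congruent.

**Theorem B.** *Let $L$ be a connected isoparametric submanifold of any simply connected symmetric space $M$. There are a horospherical projection $\pi:M\to F$ and a Riemannian product decomposition $F=F_\sigma\times F_0\times F_1\times\dots\times F_s$ such that, near each of its points,*
$$L=\pi^{-1}(L_\sigma\times L_0\times L_1\times\dots\times L_s),$$
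*where:*

1. *$L_\sigma$ is a regular orbit of a Hermann action on $F_\sigma$;*
2. *$F_0$ is Euclidean and $L_0\subset F_0$ is isoparametric;*
3. *$L_i\subset F_i$ is a hypersurface for $i\ge1$;*
4. *for each $i\geq 0$, the preimage of $L_i$ under $M\to F_i$ is isoparametric in $M$.*

*If $L$ is closed and embedded, the equality holds globally. Conversely, every submanifold of this form is isoparametric.*

No completeness, fullness, analyticity or curvature-adaptedness is assumed. The classification of isoparametric hypersurfaces is a separate problem, which we do not address.

**Corollary C.** *Let $M$ be irreducible and let $L$ be connected and isoparametric of codimension at least two. Then either $L$ is open in a regular Hermann orbit, or the Killing fields in the nilradical of some proper parabolic subalgebra are tangent to $L$.*

*The first alternative holds if $M$ is compact. It also holds if $L$ is closed and embedded and has a totally geodesic focal submanifold.*

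**Outline.** The normal spaces of $L$ are abelian subalgebras of $\mathfrak g$, so they grade $\mathfrak g^{\mathbb C}$. Their first derivative produces a Lagrangian subspace that is closed under brackets of non-proportional weights (§3). Unless all normal spaces lie in one proper parabolic subalgebra, this subspace is nondegenerate in a suitable sense (§4). An algebraic rigidity result (§2) then produces the involution, and the focal set gives the splitting (§5).

## 2. Algebraic rigidity

In this section Lie algebras are complex and finite-dimensional. Let $V$ be a Euclidean vector space. Let $\mathfrak g=\bigoplus\mathfrak g_\beta$ be graded by weights $\beta\in V^*\otimes\mathbb C$, each a complex multiple of a real covector.

A *line* is a one-dimensional subspace $\ell\subset V^*$. Let $\mathfrak g_\ell$ be the sum of the $\mathfrak g_\beta$ with $0\neq\beta\in\ell\otimes\mathbb C$, and put $\mathfrak m=\bigoplus_\ell\mathfrak g_\ell$.

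A subspace $A\subset\mathfrak m$ is *split* if $A=\bigoplus A_\ell$ with $A_\ell\subset\mathfrak g_\ell$. Write $\widehat A$ for the smallest graded subspace containing $A$, and $\langle A\rangle$ for the subalgebra generated by $A$. For split $A,A'$ define
$$A*A'=\operatorname{span}\{[X,Y]_{\ell''}: X\in A_\ell,\ Y\in A'_{\ell'},\ \ell\ne\ell',\ \ell''\text{ any line}\}.$$
Subscripts on vectors denote components.

If $X\in\mathfrak g_\ell$, $Y\in\mathfrak g_{\ell'}$ and $\ell\neq\ell'$, the terms $[X_\beta,Y_\gamma]$ have pairwise distinct nonzero weights, none on $\ell$ or $\ell'$. Consequently
$$A*A'\subset C\quad\Longrightarrow\quad \widehat A*\widehat{A'}\subset\widehat C. \tag{2.1}$$

**Lemma 2.1.** *Let $C\subset P\subset\mathfrak m$ be graded, with $P*P\subset C$. Then $\overline P=\langle P\rangle\cap\mathfrak m$ satisfies $\overline P*\overline P\subset C$ and $\overline P_\ell=\langle P_\ell\rangle\cap\mathfrak g_\ell$.*

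*Proof.* Fix $\ell$. The elements of $\mathfrak g_0+\mathfrak g_\ell$ that map $\bigoplus_{\ell'\ne\ell}P_{\ell'}$ into $\bigoplus_{\ell'\ne\ell}C_{\ell'}$ form a subalgebra containing $P_\ell$. We may therefore replace $P_\ell$ by $\langle P_\ell\rangle\cap\mathfrak g_\ell$ without affecting the hypothesis. Do this for each line in turn. Afterwards $\sum_\ell\langle P_\ell\rangle$ is invariant under $\operatorname{ad}P$, so it equals $\langle P\rangle$. ∎

From now on, assume that on each simple ideal the weights are all real or all imaginary. Call a simple algebra *thick* if its nonzero weights occupy at least two lines.

**Lemma 2.2.** *Let $\mathfrak g,\mathfrak g'$ be simple and thick.*

*(a) For each $\ell$, the space $U=\bigoplus_{\ell'\ne\ell}\mathfrak g_{\ell'}$ satisfies $U+[U,U]=\mathfrak g$. Hence $U$ has zero centralizer and $\mathfrak m*\mathfrak m=\mathfrak m$.*

*(b) If $I\neq0$ is split and $\mathfrak m*I\subset I$, then $I=\mathfrak m$.*

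*(c) Let $\varphi:\mathfrak m\to\mathfrak m'$ be a linear surjection with $\varphi(\mathfrak g_\ell)\subset\mathfrak g'_\ell$ that preserves brackets between different lines. Then $\varphi$ extends to an isomorphism $\mathfrak g\to\mathfrak g'$, and there is a constant $c\ne0$ with $\varphi(\mathfrak g_\beta)=\mathfrak g'_{c\beta}$ for all $\beta$.*

*Proof.* (a) The space $U$ is invariant under the complementary subalgebra $\mathfrak g_0+\mathfrak g_\ell$. So $U+[U,U]$ is a nonzero ideal.

(b) Let $X\in I_\ell$ and $Y\in\mathfrak g_\gamma$, with $\gamma$ off $\ell$. The terms $[Y,X_\beta]$ lie on distinct lines. Hence $I'=\mathfrak m*I$ is graded. It is nonzero by (a), and $\mathfrak m*I'\subset I'\subset I$.

In $\mathfrak g\oplus\mathfrak g$ put $P=\operatorname{diag}\mathfrak m+(I'\oplus0)$. Then $P*P\subset P$, and $\langle P\rangle=\mathfrak g\oplus\mathfrak g$ by simplicity. Lemma 2.1 and (a) give $P=\mathfrak m\oplus\mathfrak m$, so $I'=\mathfrak m$.

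(c) By (b), $\varphi$ is injective. Write $\varphi=\sum_{c\neq 0}\varphi_c$ with $\varphi_c(\mathfrak g_\beta)\subset\mathfrak g'_{c\beta}$. For weight vectors $X,Y$ on different lines, comparing weights gives
$$\varphi_c[X,Y]=[\varphi_cX,\varphi_cY],\qquad[\varphi_cX,\varphi_{c'}Y]=0\quad(c\ne c').$$
By the first identity and (b), a nonzero $\varphi_c$ is bijective. By the second identity and (a), all other $\varphi_{c'}$ then vanish.

Rescale the grading of $\mathfrak g'$ so that $c=1$. The graph $\Gamma$ of $\varphi$ is graded, and $\Gamma*\Gamma\subset\Gamma$. The algebra $\langle\Gamma\rangle$ projects onto both factors. It is not $\mathfrak g\oplus\mathfrak g'$, by Lemma 2.1 and (a). So it is the graph of a graded isomorphism. ∎

**Lemma 2.3.** *Let $\mathfrak g$ be simple and thick. Let $A$ be split, with $A*A\subset A$, $\widehat A=\mathfrak m$, and $\dim A_\ell\ge\frac12\dim\mathfrak g_\ell$ for all $\ell$. Then either $A=\mathfrak m$, or $A=\mathfrak m\cap\operatorname{Fix}\sigma$ for an involutive automorphism $\sigma$ with $\sigma\mathfrak g_\beta=\mathfrak g_{-\beta}$. In both cases $A*A=A$.*

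*Proof.* We may assume that the weights are real. For $\beta\ne0$ put
$$I_\beta=\Big\{X_\beta: X\in A\cap\bigoplus_{t\ge1}\mathfrak g_{t\beta}\Big\}.$$
Take such an $X$, an element $Y\in A_{\ell'}$ on another line, and a weight $\gamma$ on $\ell'$. The component of $[Y,X]$ on the line of $\beta+\gamma$ is $\sum_{t\ge1}[Y_{t\gamma},X_{t\beta}]$, and it belongs to $A$. Thus $[Y_\gamma,X_\beta]\in I_{\beta+\gamma}$.

Since $\widehat A=\mathfrak m$, the space $I=\bigoplus I_\beta$ satisfies $\mathfrak m*I\subset I$. So $I=\mathfrak m$ or $I=0$. If $I=\mathfrak m$, descending induction along each ray of weights gives $A=\mathfrak m$.

Suppose $I=0$. Orient each line, and let $\varepsilon$ act by $+1$ on its positive weight spaces and by $-1$ on its negative ones. Then $A_\ell$ meets both eigenspaces of $\varepsilon$ trivially. The dimension bound gives $\mathfrak m=A\oplus\varepsilon A$. Note that $\varepsilon A$ does not depend on the orientations.

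Three distinct coplanar lines $\ell,\ell',\ell''$ can be oriented by covectors $\beta$, $\gamma$, $\beta+\gamma$. With these orientations,
$$[\varepsilon X,Y]_{\ell''}=[X,\varepsilon Y]_{\ell''}=\varepsilon[X,Y]_{\ell''}\qquad(X\in\mathfrak g_\ell,\ Y\in\mathfrak g_{\ell'}).$$
Hence $A*\varepsilon A\subset\varepsilon A$ and $\varepsilon A*\varepsilon A=A*A$. As $\mathfrak m*\mathfrak m=\mathfrak m$, we get $A*A=A$.

The map $\sigma$ equal to $1$ on $A$ and $-1$ on $\varepsilon A$ now satisfies the hypotheses of Lemma 2.2(c). It is an involution that anticommutes with $\varepsilon$, so its constant is $c=-1$. ∎

Now let $\mathfrak g$ be reductive, with a nondegenerate invariant symmetric form $\mathcal B$. Suppose the grading is the weight decomposition for commuting semisimple elements $\xi_v$, depending linearly on $v\in V$.

Choose a unit covector in each line, again denoted $\ell$, and let $n_\ell\in V$ be its dual vector. Then
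$$\Omega(X,Y)=\sum_\ell\mathcal B(\xi_{n_\ell},[X_\ell,Y_\ell])$$
is a symplectic form on $\mathfrak m$. Different lines, and different simple ideals, are $\Omega$-orthogonal.

Let $\mathfrak g^t$ be the sum of the thick simple ideals. Superscripts denote projections to ideals.

**Proposition 2.4.** *Let $\Lambda\subset\mathfrak h\subset\mathfrak m$ be split subspaces. Suppose that $\Lambda$ is Lagrangian, $\mathfrak h*\Lambda\subset\Lambda$, and $\widehat{\mathfrak h}\supset\mathfrak m^t$. Then $\mathfrak g^t$ has an involutive automorphism $\sigma$, preserving $\mathfrak m^t$, such that*
$$\mathfrak h^t=\mathfrak m^t\cap\operatorname{Fix}\sigma,\qquad \mathfrak h^t*\mathfrak h^t=\mathfrak h^t,\qquad\mathcal B(\xi_v,\operatorname{Fix}\sigma)=0.$$

*Proof.* Since $\Lambda$ is Lagrangian, for any sum $S$ of simple ideals we have
$$\Lambda\cap\mathfrak m^S=\text{the $\Omega$-orthogonal complement of }\Lambda^S\text{ in }\mathfrak m^S.\tag{2.2}$$
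In particular, $\Lambda^S$ has at least half the dimension on every line.

Let $\mathfrak i$ be a thick simple ideal. By (2.1) and Lemma 2.2(b), $\widehat{\Lambda^{\mathfrak i}}=\mathfrak m^{\mathfrak i}$. So Lemma 2.3 applies to $\Lambda^{\mathfrak i}$, and there are two cases.

*Type I: $\Lambda^{\mathfrak i}=\mathfrak m^{\mathfrak i}\cap\operatorname{Fix}\sigma$, where $\sigma$ reverses weights.* By (2.2) and a dimension count, $\Lambda^{\mathfrak i}\subset\Lambda$.

Let $X\in\mathfrak h^{\mathfrak i}_\ell$ and $Y\in\Lambda^{\mathfrak i}_{\ell'}$ with $\ell'\ne\ell$. Since $X+\sigma X\in\Lambda^{\mathfrak i}$, the element $[X-\sigma X,Y]$ lies in $\Lambda^{\mathfrak i}$. It is also negated by $\sigma$, so it vanishes. Separating weights shows that $X-\sigma X$ centralizes $\mathfrak i_{\ell'}$ for all $\ell'\ne\ell$. Thus $X=\sigma X$, and $\mathfrak h^{\mathfrak i}=\Lambda^{\mathfrak i}$.

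Finally, $\sigma\xi_v^{\mathfrak i}=-\xi_v^{\mathfrak i}$, so $\xi_v\perp\operatorname{Fix}\sigma$.

*Type II: $\Lambda^{\mathfrak i}=\mathfrak m^{\mathfrak i}$.* The space $\Lambda*\Lambda\subset\Lambda\cap\mathfrak m^t$ projects onto $\mathfrak m^{\mathfrak i}$. We can therefore choose a minimal sum $S$ of thick simple ideals for which $\Gamma=\Lambda\cap\mathfrak m^S$ has $\Gamma^{\mathfrak i}\ne0$. Note that $\mathfrak h*\Gamma\subset\Gamma$.

Let $\mathfrak j\subset S$ be simple. Minimality has three consequences: $\mathfrak j$ has type II, $\Gamma^{\mathfrak j}\ne0$, and for $X\in\Gamma$ the equation $X^{\mathfrak j}=0$ implies $X^{\mathfrak i}=0$. Lemma 2.2(b) gives $\Gamma^{\mathfrak j}=\mathfrak m^{\mathfrak j}$. By Lemma 2.2(c), the map $X^{\mathfrak j}\mapsto X^{\mathfrak i}$ extends to an isomorphism $\mathfrak j\to\mathfrak i$. Under these identifications, $\Gamma$ is the diagonal copy of $\mathfrak m^{\mathfrak i}$.

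For $X\in\mathfrak h_\ell$, the relation $\mathfrak h*\Gamma\subset\Gamma$ says that $X^{\mathfrak j}-X^{\mathfrak i}$ centralizes $\mathfrak i_{\ell'}$ for all $\ell'\ne\ell$. Hence $\mathfrak h^S=\Lambda^S=\Gamma$. By (2.2), $\Gamma$ is Lagrangian in $\mathfrak m^S$, so $S$ has exactly two summands.

Let $\sigma$ exchange them. Then $\operatorname{Fix}\sigma=\Gamma+[\Gamma,\Gamma]$, which is orthogonal to $\xi_v$ because $\Gamma$ is split and isotropic. Also $\Gamma*\Gamma=\Gamma$.

Since $\Lambda^S=\Gamma\subset\Lambda$ for each such pair, distinct pairs are disjoint. The product of all these involutions has the stated properties. ∎

## 3. Flat submersions

Let $\mathfrak g$ again be the real transvection algebra of $M$. Each $x\in M$ gives a decomposition $\mathfrak g=\mathfrak k_x\oplus\mathfrak p_x$, and we identify $T_xM=\mathfrak p_x$. Let $\mathcal B$ be the invariant form that induces the metric and makes this decomposition orthogonal. The Killing field $Y\in\mathfrak g$ is orthogonal to $X\in T_xM$ exactly when $\mathcal B(Y,X)=0$.

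Write $D$ for the Levi-Civita connection, $[\![\,,]\!]$ for the bracket of vector fields, and $[\,,]$ for the bracket of $\mathfrak g$. We complexify without further notice.

A *flat submersion* is a real analytic map $f:\mathcal O\to V$, on a connected open set $\mathcal O\subset M$, such that the gradients $\xi_v$ of the functions $f_v=\langle f,v\rangle$ satisfy
$$\langle\xi_v,\xi_w\rangle=\langle v,w\rangle,\qquad D_{\xi_v}\xi_w=0.\tag{3.1}$$
The vectors $\xi_v(x)$ are tangent to a flat, so they are commuting semisimple elements of $\mathfrak g$. As elements of $\mathfrak g$, they are constant along that flat.

The symmetric operators $S_v=D\xi_v$ commute, by the Ricci equation. Put
$$J_x(v)=\det\Big(\cosh\operatorname{ad}\xi_v+\frac{\sinh\operatorname{ad}\xi_v}{\operatorname{ad}\xi_v}\,S_v\Big)\Big|_{\mathfrak p_x}.$$
This is an entire function of $v\in V\otimes\mathbb C$. For small real $v$, it is the Jacobian at $x$ of the map $y\mapsto\exp\xi_v(y)$.

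Following Koike's idea of complex focal radii [K1], we call $f$ *equifocal* if the set
$$Z=f(x)+\{v:J_x(v)=0\}\subset V\otimes\mathbb C$$
does not depend on $x$.

Let $L$ be isoparametric. By [HLO, §2], it is locally the zero fibre of a smooth map $f$ satisfying (3.1), and $J_x=J$ is independent of $x\in L$. Then $J_y(v)=J(f(y)+v)/J(f(y))$ for nearby $y$, and so
$$\Delta f_v=(\partial_v\log J)\circ f.$$
By elliptic regularity $f$ is analytic. Thus $f$ is an equifocal flat submersion.

Conversely, the fibres of a flat submersion are isoparametric if $\Delta f$ is locally a function of $f$. Note also that a Killing field tangent to one fibre annihilates $f$ nearby, because $\xi_v$ is constant along the flats.

**Hermann actions are hyperpolar.** We recall the standard argument, since we allow arbitrary scalings. If the normal space $\nu$ of an orbit of a closed group is abelian, the flat $\exp\nu$ meets all orbits orthogonally.

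At a principal point of a Hermann action, let $\nu'=\{X\in\mathfrak p_x:\sigma X=-X\}$. It differs from $\nu$ by a rescaling on each de Rham factor. The isotropy algebra acts trivially on $\nu'$ and contains $[\nu',\nu']$. Since elements of $\mathfrak p_x$ are semisimple, $\nu'$ is abelian, and hence so is $\nu$.

### Structure equations

In the rest of §§3–5 we shrink $\mathcal O$ freely. We may thus assume that the finitely many families of subspaces below are smooth subbundles, and that the weights and lines vary smoothly and remain distinct.

Grade $\mathfrak g^{\mathbb C}$ by the elements $\xi_v(x)$. The weights are real on noncompact ideals and imaginary on compact ones, so §2 applies at each point.

Differentiating $[\xi_v,\xi_w]=0$ gives $\beta(w)(d\xi_v)_\beta=\beta(v)(d\xi_w)_\beta$. Hence there are unique real one-forms $\omega$, with values in $\mathfrak m$, and $c_v$, with values in $\mathfrak g_0$, such that
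$$d\xi_v(X)=[\omega(X),\xi_v]+c_v(X).$$

On the trivial bundle $\mathcal O\times\mathfrak g$ define $\nabla=d-\operatorname{ad}\omega$. This connection preserves the bracket, the form $\mathcal B$ and all ideals, and $\nabla\xi_v=c_v$.

Differentiate $[\xi_v,Y]=\beta(v)Y$ for a section $Y$ of $\mathfrak g_\beta$. It follows that $\nabla$ preserves every weight space, and that
$$\operatorname{ad}c_v(X)=X(\beta(v))\quad\text{on }\mathfrak g_\beta.\tag{3.2}$$
Flatness of $d$ therefore splits into the two equations
$$\nabla_X\omega(Y)-\nabla_Y\omega(X)+[\omega(X),\omega(Y)]_{\mathfrak m}=\omega([\![X,Y]\!]),\tag{3.3}$$
$$R^\nabla(X,Y)=-\operatorname{ad}[\omega(X),\omega(Y)]_0.\tag{3.4}$$

We also have $d\xi_v(X)=S_vX+[X,\xi_v]$. Comparing components in $\mathfrak k_x$ and $\mathfrak p_x$ gives
$$\omega(X)_{\mathfrak p}=X_{\mathfrak m},\qquad S_vX=[\omega(X)_{\mathfrak k},\xi_v]+c_v(X).\tag{3.5}$$
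The symmetry of $S_v$ now reads
$$\mathcal B(\xi_v,[\omega(X),\omega(Y)])=\langle c_v(X),Y\rangle-\langle c_v(Y),X\rangle.\tag{3.6}$$

Put $\mathfrak p_\ell=\mathfrak p_x\cap\mathfrak g_\ell$ and $\mathfrak p_0=\mathfrak p_x\cap\mathfrak g_0$. Since $\operatorname{ad}\xi_{n_\ell}$ exchanges the $\mathfrak k$- and $\mathfrak p$-parts of $\mathfrak g_\ell$, we have $\dim\mathfrak p_\ell=\frac12\dim\mathfrak g_\ell$.

Let $T_\lambda$, for $\lambda\in V^*$, be the joint eigenspaces of the $S_v$. Define
$$E_\ell=\mathfrak p_\ell+\sum_{0\ne\lambda\in\ell}T_\lambda,\qquad E_0=\mathfrak p_0\cap T_0.$$
From now on we consider only lines with $E_\ell\ne0$.

**Lemma 3.1.** *The sum $T_xM=E_0\oplus\bigoplus E_\ell$ is orthogonal, and the following hold.*

*(a) The forms $\omega$ and $c_v$ vanish on $E_0$. For $X\in E_\ell$ we have $\omega(X)\in\mathfrak g_\ell$ and $c_v(X)=\ell(v)c(X)$, with $c(X)\in E_\ell$.*

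*(b) The space $\Lambda_\ell=\omega(E_\ell\cap\ker c)$ is Lagrangian in $\mathfrak g_\ell$.*

*(c) We have $J_x(v)=\prod_\ell j_\ell(\ell(v))$, where*
$$j_\ell(t)=\det\Big(\cosh t\sqrt Q+\frac{\sinh t\sqrt Q}{\sqrt Q}S\Big),\qquad S=S_{n_\ell}|_{E_\ell},\quad Q=(\operatorname{ad}\xi_{n_\ell})^2|_{E_\ell}.$$

*Proof.* If $\ell(v)=0$, then (3.5) shows that $\operatorname{im}S_v\perp\mathfrak p_\ell$. Hence $T_\lambda\perp\mathfrak p_\ell$ whenever $\lambda\notin\ell$. This gives the orthogonal decomposition.

It also shows that $S_v$ preserves $E_\ell$ and equals $\ell(v)S$ there. Moreover $E_\ell=\mathfrak p_\ell\oplus(E_\ell\cap\mathfrak p_0)$. Statement (c) follows, and (a) follows from (3.5).

Since $E_\ell=\mathfrak p_\ell+\operatorname{im}S$, the map $c:E_\ell\to E_\ell\cap\mathfrak p_0$ is onto. Its kernel therefore has dimension $\dim\mathfrak p_\ell$. If $c(X)=0$ and $\omega(X)=0$, then $X\in E_0$ by (3.5). So $\omega$ is injective on this kernel. Its image is isotropic by (3.6). ∎

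Put $\mathfrak h_\ell=\omega(E_\ell)$, $\mathfrak h=\bigoplus\mathfrak h_\ell$ and $\Lambda=\bigoplus\Lambda_\ell$.

**Lemma 3.2.** *If $X\perp E_\ell$, then $\nabla_X$ preserves $\mathfrak h_\ell$. Moreover $\mathfrak h*\mathfrak h\subset\mathfrak h$. If the lines do not depend on $x$, then also $\mathfrak h*\Lambda\subset\Lambda$.*

*Proof.* Let $Y$ be a section of $E_\ell$. Let $X$ be a section of $E_0$, or of $E_{\ell'}$ with $\ell'\ne\ell$. The $\ell$-component of (3.3) gives the first claim. For $\ell''\ne\ell,\ell'$, the $\ell''$-component is
$$[\omega(X),\omega(Y)]_{\ell''}=\omega([\![X,Y]\!]_{\ell''}),\tag{3.7}$$
where the subscript on the right denotes projection to $E_{\ell''}$. This gives the second claim.

Suppose the lines are constant, $X\in E_{\ell'}$ and $c(Y)=0$. For $v\in\ker\ell'$ we have $\nabla_X\xi_v=\nabla_Y\xi_v=0$. By (3.4),
$$0=\nabla_{[\![X,Y]\!]}\xi_v=\sum_{\ell''}\ell''(v)\,c([\![X,Y]\!]_{\ell''}).$$
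The summands are mutually orthogonal. So $c([\![X,Y]\!]_{\ell''})=0$ for $\ell''\ne\ell'$, and (3.7) gives the third claim. ∎

## 4. Reduced submersions

Call $f$ *reduced* if no proper parabolic subalgebra of $\mathfrak g$ contains all the $\xi_v(x)$. By analyticity, this property survives shrinking $\mathcal O$. In this section $f$ is reduced.

We use the following standard dichotomy: an algebraic subalgebra of a real semisimple Lie algebra either lies in a proper parabolic subalgebra or is invariant under some Cartan involution. The first case occurs if its unipotent radical is nontrivial [BoT], and the second if it is reductive [Mo]. A similar dichotomy underlies [BT].

**Lemma 4.1.** *Let $\mathfrak s\subset\mathfrak g$ be a subalgebra normalized by all the $\xi_v(y)$, $y\in\mathcal O$. If $\mathfrak s^{\mathbb C}$ contains $\mathfrak h$ at a point $x$, then it contains $\mathfrak m$ at $x$.*

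*Proof.* Let $\mathfrak u$ be the normalizer of $\mathfrak s$. It contains the centre and lies in no proper parabolic subalgebra. So the algebraic subalgebra $\mathfrak u\cap[\mathfrak g,\mathfrak g]$ is invariant under a Cartan involution.

Change the sign of $\mathcal B$ on the compact ideals. The new form is a positive multiple of the Killing form on each simple ideal, so it is nondegenerate on $\mathfrak u$. For $\beta\ne0$, it equals $\pm\mathcal B$ on $\mathfrak g_\beta\times\mathfrak g_{-\beta}$.

Since $\mathfrak u^{\mathbb C}$ is graded, $\Omega$ is nondegenerate on $\mathfrak u^{\mathbb C}\cap\mathfrak m$. This subspace contains the Lagrangian $\Lambda$, so it equals $\mathfrak m$.

Thus $\mathfrak s^{\mathbb C}\cap\langle\mathfrak m\rangle$ is an ideal of the semisimple ideal $\langle\mathfrak m\rangle$. Its intersection with $\mathfrak m$ is again nondegenerate and contains $\Lambda$, so it too equals $\mathfrak m$. ∎

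**Proposition 4.2.** *(a) $\widehat{\mathfrak h}\supset\mathfrak m^t$.*

*(b) After shrinking $\mathcal O$, every $j_\ell$ has a complex zero at every point.*

*Proof.* (a) Put $P^0_\ell=\widehat{\mathfrak h}_\ell$. Let $P^{i+1}_\ell$ be spanned by the sections of $P^i_\ell$ and their $\nabla$-derivatives along $E_\ell$. These graded bundles stabilize at a bundle $P_\ell$.

We claim that $\nabla_X$ preserves $P^i_\ell$ for $X\perp E_\ell$. For $i=0$ this follows from Lemma 3.2. For $Y\in E_\ell$, equation (3.4) gives
$$\nabla_X\nabla_Y=\nabla_Y\nabla_X+\nabla_{[\![X,Y]\!]},$$
which proves the induction step. Hence $P=\bigoplus P_\ell$ is $\nabla$-parallel.

Next we claim that $[P^i_\ell,P^j_{\ell'}]\subset\widehat{\mathfrak h}$ for $\ell\ne\ell'$. For $i=j=0$, use Lemma 3.2 and (2.1). For the induction step, take sections $Y$ of $P^i_\ell$ and $Y'$ of $P^j_{\ell'}$, and let $X\in E_\ell$. Then
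$$[\nabla_XY,Y']=\nabla_X[Y,Y']-[Y,\nabla_XY'].$$
The first term on the right lies in $\widehat{\mathfrak h}$ because $[Y,Y']$ has no $\ell$-component. The second lies in $\widehat{\mathfrak h}$ by the previous claim. Thus $P*P\subset\widehat{\mathfrak h}$.

The bundle $\langle P\rangle$ is $\nabla$-parallel and contains the values of $\omega$. It is therefore $d$-parallel, that is, a fixed subalgebra of $\mathfrak g^{\mathbb C}$. It is defined over $\mathbb R$. Being graded at every point, it is normalized by all the $\xi_v(y)$.

Lemma 4.1 gives $\langle P\rangle\supset\mathfrak m$. Lemma 2.1 then yields
$$\mathfrak m^t=\mathfrak m*\mathfrak m\subset\widehat{\mathfrak h},\qquad\langle P_\ell\rangle\supset\mathfrak g_\ell.\tag{4.1}$$

(b) Having a zero is an open condition. So suppose that $j_\ell$ has no zero at any point of an open set. As $j_\ell$ has exponential type, $j_\ell(t)=e^{at}$, and
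$$\operatorname{tr}(Q-S^2)=(\log j_\ell)''(0)=0.$$

We now use the classical Riccati comparison argument. Since $j_\ell$ has no real zero, the solution of $S'+S^2=Q$ with $S(0)=S$ exists on all of $\mathbb R$. For compactly supported $Y:[0,\infty)\to E_\ell$,
$$0\le\int_0^\infty|Y'-S(t)Y|^2=\langle SY(0),Y(0)\rangle+\int_0^\infty\big(|Y'|^2+\langle QY,Y\rangle\big).$$
This forces $Q\ge0$. Taking the infimum for fixed $Y(0)$ gives $\sqrt Q+S\ge0$. Reversing time gives $\sqrt Q-S\ge0$.

The product of these two positive semidefinite operators has trace zero, so it vanishes. Its symmetric part gives $S^2=Q$.

Hence $E_\ell=\mathfrak p_\ell$, the map $c$ vanishes on $E_\ell$, and $\mathfrak h_\ell=\Lambda_\ell$. By (3.5), $[\omega(X),\xi_{n_\ell}]=\omega(SX)$ for $X\in E_\ell$. So $\mathfrak h_\ell=\bigoplus\mathfrak h_\beta$ is graded. As it is Lagrangian, $\mathfrak h_\beta$ is the $\mathcal B$-annihilator of $\mathfrak h_{-\beta}$ in $\mathfrak g_\beta$.

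Take sections $X,Y$ of $E_\ell$ with $\omega(X)\in\mathfrak h_\beta$ and $\omega(Y)\in\mathfrak h_\gamma$. Separating weights in (3.3) shows that $[\omega(X),\omega(Y)]_{\mathfrak m}\in\mathfrak h_\ell$, and that $\nabla_X$ preserves $\mathfrak h_\gamma$ for $\gamma\ne\beta$. It then also preserves $\mathfrak h_\beta$, the annihilator of $\mathfrak h_{-\beta}$.

So $\mathfrak h_\ell$ is parallel, and $P_\ell=\mathfrak h_\ell$. By (3.4), $[\mathfrak h_\ell,\mathfrak h_\ell]_0$ normalizes $\mathfrak h_\ell$. Therefore $\langle P_\ell\rangle\cap\mathfrak g_\ell=\mathfrak h_\ell\ne\mathfrak g_\ell$, contradicting (4.1). ∎

## 5. The splitting theorem

**Theorem 5.1.** *Let $f$ be a reduced equifocal flat submersion. There are orthogonal decompositions*
$$M=M_\sigma\times M_0\times M_1\times\dots\times M_s,\qquad V=V_\sigma\oplus V_0\oplus V_1\oplus\dots\oplus V_s$$
*in which $f$ is locally a product of flat submersions $f_\sigma,f_0,\dots,f_s$ with the following properties. The fibres of $f_\sigma$ are open in regular orbits of a Hermann action. The space $M_0$ is Euclidean and $f_0$ has isoparametric fibres. Finally, $\dim V_i=1$ for $i\ge1$.*

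*Proof.* **Step 1: the lines and the weights on $\mathfrak g^t$ are constant.** By Lemma 3.1(c), $Z$ is a countable union of hyperplanes in finitely many directions. By Proposition 4.2(b), every line is conormal to one of them. So the lines do not depend on $x$.

Let $\beta$ be a weight on $\ell$. Its derivatives are multiples of $\ell$. By (3.2), its derivative along $E_{\ell'}$ is also a multiple of $\ell'$, and its derivative along $E_0$ is zero. So $\beta$ is constant along $E_\ell^\perp$.

If $\beta$ occurs in $\mathfrak g^t$, then by Lemma 2.2(a) it is a sum of two weights off $\ell$. Hence it is constant along $E_\ell$ as well.

**Step 2: the involution is constant.** The ideal $\mathfrak g^t$ is real and invariant under the symmetries of $M$. It thus corresponds to a factor of a product $M=M^t\times M'$. By Lemma 3.2 and Proposition 4.2(a), Proposition 2.4 gives an involution $\sigma_x$ of $\mathfrak g^t$ at each point.

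The bundle $\mathfrak h^t_\ell$ is parallel along $E_\ell^\perp$. Since $\mathfrak h^t=\mathfrak h^t*\mathfrak h^t$, it is spanned by components of brackets from other lines. So it is parallel along $E_\ell$ too.

On $\mathfrak m^t$, the map $\sigma_x$ is the reflection in $\mathfrak h^t$ with respect to the Killing form, and $\mathfrak m^t$ generates $\mathfrak g^t$. Therefore $\sigma_x$ is smooth, real and $\nabla$-parallel. It commutes with $\operatorname{ad}\omega(X)$, because $\omega(X)^t\in\mathfrak h^t$. Thus $d\sigma=0$.

Let $H$ be the Hermann group of $\sigma$. Since $\mathcal B(\xi_v,\operatorname{Fix}\sigma)=0$, its Killing fields annihilate $f$.

**Step 3: the Hermann factor splits off.** Shrink $\mathcal O$ so that the $H$-orbits in $M^t$ are locally the fibres of an equifocal flat submersion $p$. Let $W$ be its target and $\eta_w$ its gradients. Then $\xi_v^t=\eta_{A(x)v}$ for linear maps $A(x):V\to W$. In particular, $p$ is reduced.

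The weights $\alpha$ of $p$ are constant, by homogeneity, and they span $W^*\otimes\mathbb C$. The weights of $f$ on $\mathfrak g^t$ are the $\alpha\circ A(x)$. So $A$ is constant, by Step 1.

It follows that $f-A^*p$ is a function on $M'$. Hence $S_v$ is block diagonal, and $J^p_x(Av)$ is a factor of $J_x(v)$. Here a superscript $p$ refers to the submersion $p$.

Let $\alpha$ be a weight with $\alpha\circ A\ne0$. By Proposition 4.2(b), $Z^p$ contains a hyperplane $\{\alpha=z\}$. For every $x$, the set $Z$ therefore contains the hyperplane
$$\{u:\alpha(Au)=z-\alpha(p(x)-Af(x))\}.$$
As $Z$ contains only countably many hyperplanes, $\alpha(p-Af)$ is constant. These weights $\alpha$ span $W^*\otimes\mathbb C$, because $\mathfrak m^t$ generates $\mathfrak g^t$. So $p-Af$ is constant, which means that $\eta_w=\xi_{A^*w}$.

Thus $\xi_v$ is tangent to $M^t$ for $v\in\operatorname{im}A^*$, and tangent to $M'$ for $v\in\ker A$. Up to an isometry of the target, $f=p\times f'$. The factor $f'$ is reduced and equifocal, and it has no thick ideals. We may now assume that $\mathfrak g^t=0$.

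**Step 4: the hypersurface factors split off.** Let $\ell$ be a line with $\mathfrak g_\ell\ne0$, and put $n=n_\ell$. Let $M^\ell$ be the product of the irreducible factors that have nonzero weights on $\ell$. These factors have no weights on other lines.

For $v\in\ker\ell$, the function $f_v$ is therefore independent of the $M^\ell$-coordinate, whereas $f_n$ is not. Moving $x$ along $M^\ell$ changes $f(x)$ by $rn$, where $r$ fills an interval. It leaves $J_x|_{\ker\ell}$ unchanged.

Let $\ell'\ne\ell$, and let $\{\ell'=z\}$ be a hyperplane in $Z$. The nonzero entire function $J_x|_{\ker\ell}$ vanishes on all the hyperplanes
$$\ell'(v)=z-\ell'(f(x))-r\,\ell'(n).$$
This forces $\ell'(n)=0$.

So $\xi_n$ has components only in $M^\ell$ and in the Euclidean factor. By Lemma 3.1(a), $d\xi_n$ vanishes on $E_\ell^\perp$, and $d\xi_v$ vanishes on $E_\ell$ for $v\in\ker\ell$.

We may assume that the maps $\xi_n$ and $(\xi_v)_{v\in\ker\ell}$ have constant rank. Their fibres are transversal. For $x,y$ near a given point, the fibre of the first through $x$ thus meets the fibre of the second through $y$. Hence
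$$\mathcal B(\xi_n(x),\xi_v(y))=0\qquad(v\in\ker\ell).$$
Only the Euclidean components contribute to this expression.

Let $M_1$ be the product of $M^\ell$ and the span of the Euclidean components of the $\xi_n(x)$. Then $f_n$ is a function on $M_1$, and the $f_v$ with $v\in\ker\ell$ are functions on the complementary factor. We split off $f_n$ and repeat.

**Step 5: conclusion.** Eventually no nonzero weights remain, and the remaining map $f_0$ depends only on a Euclidean factor. We adjoin any unused non-flat factors to $M_\sigma=M^t$, with $\sigma=1$ on them.

By analyticity, the product structure and the $H$-invariance extend to the original domain. For $f_0$ we have $J_x(v)=\prod(1+\lambda(v))^{\dim T_\lambda}$. Equifocality then says that its fibres have constant principal curvatures along parallel normal fields, so they are isoparametric.

Finally, $H$ has cohomogeneity $k=\dim V_\sigma$. At any point of the domain, the slice representation of the connected isotropy group has cohomogeneity $k$ and fixes the $k$ independent gradients of $f_\sigma$. Hence the slice has dimension $k$, and the orbit is regular. ∎

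## 6. Proofs of the main results

### Proof of Theorem B

Represent $L$ near a point $o$ as a fibre of an equifocal flat submersion $f$. Let $\mathfrak q=\mathfrak l\oplus\mathfrak n$ be minimal among the parabolic subalgebras containing all the $\xi_v(x)$. Since $\mathcal B(\mathfrak n,\mathfrak q)=0$, we have $f=\bar f\circ\pi$ near $o$, where $\bar f=f|_F$ is a flat submersion.

The map $\bar f$ is reduced. Indeed, suppose its gradients lay in a proper parabolic subalgebra of the transvection algebra of $F$. Adding $\mathfrak n$ and the ideal of $\mathfrak l$ that acts trivially on $F$ would give a parabolic subalgebra smaller than $\mathfrak q$ that contains all the $\xi_v(x)$.

In the coordinates $N\times F$, the volume element of $M$ is $e^{\rho}\,dn\,d\mathrm{vol}_F$, where $\rho$ is a linear function on the Euclidean factor of $F$. The flow of $\xi_v$ moves only the $F$-coordinate. Hence
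$$J_x(v)=e^{d\rho(\xi_v)}\bar J_x(v)\qquad(x\in F).$$
So $\bar f$ is equifocal, and Theorem 5.1 gives the decomposition near $o$.

The following conditions are analytic along the connected analytic manifold $L$: the Killing fields of $\mathfrak n$ and of $H$ are tangent to $L$, and the normal spaces, projected to $F$, split along the factors. They therefore hold everywhere. A submanifold whose tangent spaces split along the factors is locally a product. Together with the arguments of Step 5, this gives the decomposition near every point.

Suppose $L$ is closed and embedded. Then it is invariant under $N$ and $H$, and $L\cap F$ is complete and connected. De Rham's theorem, applied to the universal cover of $L\cap F$, shows that $L\cap F$ is the product of its projections to the factors. This is the global statement.

For each factor $f_i$ of $\bar f$,
$$\Delta_M(f_i\circ\pi)=\big(\Delta f_i+\langle\operatorname{grad}\rho,\operatorname{grad}f_i\rangle\big)\circ\pi.$$
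Since $\operatorname{grad}\rho$ is parallel, this depends only on the $F_i$-coordinate. Thus $\Delta f$ is a function of $f$ if and only if each $\Delta_M(f_i\circ\pi)$ is a function of $f_i\circ\pi$. For the Hermann factor this is automatic, as $F_\sigma$ has no Euclidean factor. This proves property 4 and the converse. ∎

### Proof of Corollary C

If $\mathfrak q=\mathfrak g$, then $F=M$ has a single factor. It must be $F_\sigma$, because the codimension is at least two. If $M$ is compact, there is no other choice of $\mathfrak q$.

Suppose that $\mathfrak q\ne\mathfrak g$ and that $L$ is closed and embedded. Then $N$ preserves $L$ and its focal submanifolds. The algebra of Killing fields tangent to a totally geodesic submanifold is invariant under the Cartan involution $\theta$ at any point of that submanifold. Since $\mathfrak n+\theta\mathfrak n$ generates the simple algebra $\mathfrak g$, no focal submanifold can be totally geodesic. ∎

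### Proof of Theorem A

Each listed group has an abelian normal space at a generic point of $F$, so it acts hyperpolarly.

Conversely, let $G'$ act hyperpolarly, with principal orbit $L$. The equivariant normal fields $\xi_v$ of $L$ are parallel. Apply Theorem B, keeping the notation of its proof, and write $F=B\times E$.

*The Euclidean factor.* The eigenvalues of $\operatorname{ad}\xi_v(x)$ on $\mathfrak g$ are constant, by homogeneity. For $x\in F$, let $e_v(x)$ be the $\mathfrak a$-component of $\xi_v(x)$. On each weight space $\mathfrak n_\mu$ of $\mathfrak a$,
$$\operatorname{tr}(\operatorname{ad}\xi_v(x)|_{\mathfrak n_\mu})=\mu(e_v(x))\dim\mathfrak n_\mu.$$
The left side takes finitely many values, and the weights $\mu$ span $\mathfrak a^*$. So $e_v$ is constant.

For $i\ge1$, it follows that $f_i(y,z)=\phi(y)+\langle e,z\rangle$, where $z$ is the Euclidean coordinate of $F_i$. Its function $J$ is independent of $z$. The zero set of $J$ is discrete, and it is nonempty by Proposition 4.2(b). Equifocality forces $e=0$.

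By the construction in Step 4, $F_i=B_i$ thus has no Euclidean factor. Hence $F_0=E$ and $B=B_\sigma\times B_1\times\dots\times B_s$, with $B_\sigma=F_\sigma$. The map $f_0$ is affine, so $L_0$ is an orbit of a connected subgroup $T\subset\exp\mathfrak a$.

*Homogeneity of the hypersurfaces.* Let $\mathfrak r\subset\mathfrak g$ be generated by all normal vectors of $L$. It is normalized by $G'$ and by $N$. Let $\mathfrak g_B$ be the transvection algebra of $B$. The normal vectors of $L$ are $N$-conjugates of vectors tangent to $F$, so $\mathfrak r\subset\mathfrak g_B+\mathfrak a+\mathfrak n$.

The subalgebra of $\mathfrak r$ generated by the gradients of $\bar f$ contains their derivatives and is graded. It therefore contains the space $\mathfrak h$ of $\bar f$. By Lemma 4.1 it contains the space $\mathfrak m$ of $\bar f$. Every simple ideal of $\mathfrak g_B$ has a nonzero weight, because $\bar f$ is reduced. So $\mathfrak g_B\subset\mathfrak r$, and
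$$\mathfrak g_B\subset[\mathfrak r,\mathfrak r]\subset\mathfrak g_B+\mathfrak n.$$

For $x\in F$ we have $\mathfrak q\cap\mathfrak p_x\subset\mathfrak l$. Hence $[\mathfrak r,\mathfrak r]\cap\mathfrak p_x$ is the horizontal space of the Riemannian submersion $M\to B$. By $N$-invariance this holds at every point of $M$.

Thus $G'$ permutes the fibres of this submersion and acts isometrically on $B$. Being connected, it acts on each factor separately. It is transitive on $L_\sigma\times L_1\times\dots\times L_s$. So each closed hypersurface $L_i\subset B_i$ is an orbit of a closed connected group $H_i$, which has cohomogeneity one.

*Equality of orbits.* Put $H_\sigma=H$. The group $(H_\sigma H_1\cdots H_sT)N$ has $L$ as an orbit. Its Killing fields annihilate the local submersions along $L$, so it preserves the normal fields $\xi_v$. The sets $\{\exp\xi_v(x):x\in L\}$ are therefore orbits of both this group and $G'$. They cover $M$, because $L$ is closed. ∎
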